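\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand\nph{\varphi}
\newcommand\eps{\varepsilon}
\newcommand\Ex{\mathbb{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Restriction algebras and the dichotomy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We disprove the dichotomy conjecture for restrictions of the Fourier
algebra: the circle, and indeed every non-discrete locally compact
abelian group, contains a compact set $E$ that is neither a Helson set
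nor a set of analyticity. Every function in the Besov class
$B^1_{\infty,1}$, and hence every function with a H\"older continuous
derivative, operates on $A(E)$, and
$\|e^{i\nph}\|_{A(E)}\leq C(1+\|\nph\|_{A(E)})$ for all real
$\nph\in A(E)$. We show that sublinear growth occurs only for Helson
sets, and give an application to Schur multipliers of Toeplitz type.
\end{abstract}

\maketitle

\section{Introduction}\label{s_intro}

A compact subset $E$ of a locally compact abelian group $G$ is called
a Helson set if the algebra $A(E)$ of restrictions to $E$ of the
functions in the Fourier algebra $A(G)$ coincides with $C(E)$. A
function $F$, defined on an open interval, is said to operate on
$A(E)$ if $F\circ\nph\in A(E)$ for every $\nph\in A(E)$ with values in
that interval. For a Helson set all continuous functions operate,
while real analytic functions operate for every $E$, by the
Wiener--L\'evy Theorem. Y. Katznelson \cite{k58} proved that no other
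functions operate on $A(\bb{T})$ (see \cite{hkkr} for general groups),
and $E$ is called a \emph{set of analyticity} if the same is true of
$A(E)$. The \emph{dichotomy conjecture}, which goes back to Katznelson
and the early 1960's (see \cite{kahane} and \cite{gm}), asserts that
every $E$ is either a Helson set or a set of analyticity.

The evidence for the conjecture is considerable. Sets containing
arbitrarily long arithmetic progressions \cite{kk} and sums of two
perfect sets \cite{var} are sets of analyticity, and $E$ is a Helson
set as soon as the square root operates on $A(E)$ \cite{k59}.
Katznelson and P. Malliavin \cite{km} verified the conjecture for a
class of random sets. The parallel conjecture for homogeneous Banach
algebras lying between $A(\bb{T})$ and $C(\bb{T})$ was refuted by
M. Zafran \cite{zafran}, and another counterexample to it was found by
G. Pisier \cite{pisier}. As far as we know, the conjecture for
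restriction algebras has remained open.

The problem can also be stated in terms of Schur multipliers. A
function of Toeplitz type, that is, of the form $u(st^{-1})$, is a
Schur multiplier precisely when $u$ is equivalent to a
Fourier--Stieltjes transform \cite{bf}, and a local Schur multiplier
precisely when $u$ is equivalent to a function belonging locally to
$A(G)$ \cite{stt2011}. The positive multipliers of either kind were
described by N. M. Steen, I. G. Todorov and L. Turowska
\cite{stt2014}. Thus $A(E)$ is the algebra of the Toeplitz type
multipliers restricted to the set $\{(s,t) : st^{-1}\in E\}$. Without
the Toeplitz condition, and for discrete index sets $I$ and $J$, the
dichotomy is a theorem of J. Bourgain \cite{bourgain}: the restriction
of $c_0(I)\hat\otimes c_0(J)$ to a subset $P\subseteq I\times J$ is
either $c_0(P)$ or an algebra on which only analytic functions
operate.

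In this paper we show that the dichotomy conjecture fails in every
non-discrete locally compact abelian group. We construct a compact set
$E$, which is not a Helson set, such that
$$\|F\circ\nph\|_{A(E)}\leq C\,\|F\|_{B^1_{\infty,1}}\,(1+\|\nph\|_{A(E)})$$
for all real $\nph\in A(E)$ and all $F$ in the Besov class
$B^1_{\infty,1}(\bb{R})$ (Theorem \ref{th_main}). In particular, every
function with a H\"older continuous derivative operates on $A(E)$, and
the norm of $e^{i\nph}$ grows at most linearly with the norm of
$\nph$. The linear rate cannot be improved for any set that is not a
Helson set (Proposition \ref{p_sharp}). Our method does not decide the
version of the conjecture for infinite subsets of discrete groups.

The set $E$ is obtained from Riesz products with factors
$1+\frac14 f\re\gamma$, where $\gamma$ is a distant character. Such a
factor makes $\re\gamma$ a noisy copy of a multiple of $f$, and
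averaging many copies places $f$ in $A(E)$. Products of this kind were
used to build Helson sets by N. Lev and A. Olevskii \cite{lo}, and the
plan of shrinking a set while keeping control of an object supported
on it is that of T. W. K\"orner \cite{korner} and R. Kaufman
\cite{kaufman}. The difficulty here is that the functions $f$ to be
placed in $A(E)$ are non-linear expressions in all the characters,
including those just used, and the process must not end with
$A(E)=C(E)$. Our main tool against this is an invariant, introduced in
Section \ref{s_samples}: the Fisher information carried by noisy
samples of any $r$ characters is at most a constant times $r$. In
Section \ref{s_adjoin} we show that the invariant survives the
introduction of a new factor. The underlying principle, that noise
contracts information, is familiar from the theory of noisy circuits
\cite{es}. The set is constructed in Section \ref{s_set}, and the
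functional calculus is derived in Section \ref{s_calc}.

\medskip

All groups in the paper are abelian, and the dual of a group $H$ is
denoted by $\widehat H$. Integrals over a compact group are taken with
respect to the normalised Haar measure. For a compact group $G$ we
have $\|\nph\|_{A(G)}=\sum_{\gamma}|\hat\nph(\gamma)|$, and $A(E)$
always carries the quotient norm. We write $C_{\bb{R}}(G)$ for the
space of real continuous functions, and $\cl B_G$ for the set of real
functions in the closed unit ball of $A(G)$. A \emph{density} is a
non-negative integrable function $w$ with $\int w=1$, and $\supp w$ is
the closed support of the measure $w(x)dx$. Expectation and variance
are denoted by $\Ex$ and $\Var$. For background in harmonic analysis
we refer to \cite{rudin}.

\section{Noisy samples of characters}\label{s_samples}

In this section we define the invariant and prove the estimate through
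which it controls non-linear functions of the elements of $\cl B_G$.

Until the end of Section \ref{s_set}, $G$ is an infinite compact
metrisable group whose dual $\Gamma$ satisfies one of the following
conditions.

\smallskip

(A) $\Gamma$ is not of bounded exponent. In this case we let
$\bb{K}=\bb{Q}$ and $\bb{U}=\bb{T}$.

(B) $\Gamma$ has prime exponent $p$. In this case we let
$\bb{K}=\bb{Z}/p\bb{Z}$, and $\bb{U}$ be the group of $p$-th roots of
unity.

\smallskip

\noindent The circle falls under (A). We fix a sequence
$(\gamma_n)_{n\in\bb{N}}\subseteq\Gamma$ such that, for every integer
$k$ that is non-zero in $\bb{K}$, the sequence
$(\gamma_n^k)_{n\in\bb{N}}$ eventually leaves each finite subset of
$\Gamma$. In case (B), any sequence of distinct characters will do. In
case (A), write $\Gamma$ as the union of an increasing sequence of
finite sets $\Gamma_n$. The group $\{\gamma^{n!}:\gamma\in\Gamma\}$ is
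infinite, so we can choose $\gamma_n$ with
$\gamma_n^{n!}\notin\{\chi^j:\chi\in\Gamma_n,\ |j|\leq n!\}$; then
$\gamma_n^k\notin\Gamma_n$ for $1\leq|k|\leq n$. By the
Riemann--Lebesgue Lemma and the Stone--Weierstrass Theorem,
\begin{equation}\label{eq_equi}
\lim_{n\to\infty}\int_G\Psi(x,\gamma_n(x))w(x)\,dx
=\int_G\int_{\bb{U}}\Psi(x,u)w(x)\,du\,dx
\end{equation}
for all $w\in L^1(G)$ and $\Psi\in C(G\times\bb{U})$.

By a \emph{cover} of $G$ we mean a compact metrisable group $H$, of
exponent $p$ in case (B), together with a continuous homomorphism from
$H$ onto $G$. Covers correspond by duality to the countable groups (of
exponent $p$ in case (B)) containing $\Gamma$. Functions on $G$ will
be regarded as functions on $H$; this does not change their integrals.

Let $H$ be a cover, $w$ be a density on $H$, $S\in C_{\bb{R}}(H)$ and
$\alpha=(\alpha_1,\dots,\alpha_r)\in\widehat H^r$, where $r\geq0$. Set
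$$R_z(x)=\prod_{i=1}^r\big(1+\re(\overline{z_i}\alpha_i(x))\big),
\ \ \ z\in\bb{T}^r,\ x\in H,$$
and equip $H\times\bb{T}^r$ with the probability measure
$w(x)R_z(x)\,dx\,dz$. Thus, $x$ has density $w$ and, given $x$, the
variables $z_i$ are independent, with densities
$1+\re(\overline{z_i}\alpha_i(x))$. We call $z_i$ a \emph{sample} of
$\alpha_i$, and note that
\begin{equation}\label{eq_mean}
2\,\Ex[z_i\mid x]=\alpha_i(x).
\end{equation}
Regarding $S=S(x)$ as a random variable, we let
\begin{equation}\label{eq_I}
I(w,S;\alpha)=\Var\Ex[S\mid z]
=\int_{\bb{T}^r}\frac{\big(\int_H SwR_z\big)^2}{\int_H wR_z}\,dz
-\Big(\int_H Sw\Big)^2,
\end{equation}
with the convention $0/0=0$. This is the Fisher information that the
samples carry, at $t=0$, about the parameter in the family of
densities $(1+t(S-\Ex S))w$. It lies between $0$ and $\|S\|_\infty^2$,
vanishes if $r=0$, and is unchanged when $H$ is replaced by a cover of
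$H$.

\begin{definition}\label{d_kappa}
Let $w$ be a density on $G$ and $S\in C_{\bb{R}}(G)$. We denote by
$\kappa(w,S)$ the smallest number $K\geq1$ such that
$$I(w,S;\alpha)\leq Kr$$
for every cover $H$, every $r\geq0$ and every $\alpha\in\widehat H^r$.
We also let $\delta(w,S)=\int_G|S-s|w$, where $s=\int_G Sw$.
\end{definition}

The measure $(S-s)w\,dx$ has norm $\delta(w,S)$, and the next lemma
shows that its Fourier transform is controlled by $\kappa(w,S)$. We
shall prevent our set from being a Helson set by keeping $\delta$
large and $\kappa$ bounded.

\begin{lemma}\label{l_basic}
Let $w$ and $w'$ be densities on $G$, $S\in C_{\bb{R}}(G)$ and
$s=\int_G Sw$. Then

(i) \ \ $|\int_G(S-s)\gamma w|\leq2\kappa(w,S)^{1/2}$ for every
$\gamma\in\Gamma$;

(ii) \ $|\kappa(w,S)-\kappa(w',S)|\leq8\|S\|_\infty^2\|w-w'\|_1$;

(iii) $|\delta(w,S)-\delta(w',S)|\leq3\|S\|_\infty\|w-w'\|_1$, and
$\delta(\cdot,S)$ is continuous on the densities in the weak* topology
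of measures.
\end{lemma}
\begin{proof}
(i) If $z_1$ is a sample of $\gamma$ then, by (\ref{eq_mean}), the
integral equals $2\Ex[(\Ex[S\mid z_1]-s)z_1]$. Now apply the
Cauchy--Schwarz inequality.

(ii) We have
$$I(w,S;\alpha)=\min_c\Ex(S-c)^2-\min_g\Ex(S-g(z))^2,$$
where $c$ runs over the real constants, and $g$ over the real Borel
functions, bounded in modulus by $\|S\|_\infty$. The probability
measures on $H\times\bb{T}^r$ associated with $w$ and $w'$ are at
distance $\|w-w'\|_1$. Hence each minimum changes by at most
$4\|S\|_\infty^2\|w-w'\|_1$ when $w$ is replaced by $w'$.

(iii) If $s'=\int_G Sw'$ then
$$|\delta(w,S)-\delta(w',S)|\leq|s-s'|+\Big|\int_G|S-s|(w-w')\Big|,$$
and both claims follow.
\end{proof}

We next describe the functions that will be placed in $A(E)$. For
$s\in[-1,1]$, let $\Ex_s$ be the expectation on $\{-2,2\}^n$ under
which the coordinates $X_1,\dots,X_n$ are independent with mean $s$.
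For $h:\{-2,2\}^n\to\bb{R}$, where $n\geq1$, set
$$P_h(s)=\Ex_sh,\qquad
\|h\|_*=\sqrt n\,\max_{|s|\leq1}(\Ex_sh^2)^{1/2}.$$
Then $P_h$ is a polynomial of degree at most $n$, it depends linearly
on $h$, and $|P_h|\leq\|h\|_*$ on $[-1,1]$.

\begin{definition}\label{d_adm}
Let $S\in C_{\bb{R}}(G)$. A function $f\in C_{\bb{R}}(G)$ will be
called \emph{$S$-admissible} if either

(a) $f=P_h\circ\nph$, where $\|h\|_*\leq1$ and $\nph\in\cl B_G$, or

(b) $\|f\|_\infty\leq1$ and $\|f\|_\infty\|S\|_\infty\leq1$.
\end{definition}

In both cases $\|f\|_\infty\leq1$. Note that the definition does not
involve a density.

\begin{lemma}\label{l_cov}
Let $w$ be a density on $G$, $S\in C_{\bb{R}}(G)$, $K=\kappa(w,S)$,
and let $f$ be $S$-admissible. Let $H$ be a cover,
$\alpha\in\widehat H^r$, where $r\geq0$, and $\beta\in\widehat H$. If
$z$ is the tuple of samples of $\alpha$ and $S_0=S-\Ex[S\mid z]$, then
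$$\Ex\,\big|\Ex[S_0\beta f\mid z]\big|^2
\leq8\big(K(r+1)-I(w,S;\alpha)\big).$$
\end{lemma}
\begin{proof}
Let $L=K(r+1)-I(w,S;\alpha)$; then $L\geq K\geq1$. In case (b), the
left hand side is at most $\|f\|_\infty^2\,\Ex S_0^2\leq1$.

Suppose that $f=P_h\circ\nph$ as in (a), with $h$ defined on
$\{-2,2\}^n$. Define a random pair $(\lambda,\chi)$ as follows: with
probability $|\hat\nph(\gamma)|$ it equals
$(\hat\nph(\gamma)/|\hat\nph(\gamma)|,\gamma)$, and with the remaining
probability $1-\|\nph\|_{A(G)}$ it equals $(0,1)$. For each fixed $x$,
the mean of $\re(\lambda\chi(x))$ is $\nph(x)$. Let
$(\lambda_j,\chi_j)$, $j=1,\dots,n$, be copies of this pair and
$t_1,\dots,t_n$ be uniformly distributed on $[-1,1]$, all of them
independent of each other and of $(x,z)$. Given all these variables,
let $\zeta_0,\zeta_1,\dots,\zeta_n$ be independent samples of
$\beta,\chi_1,\dots,\chi_n$, respectively. Put $X_j=2$ if
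$t_j<\re(\lambda_j\zeta_j)$ and $X_j=-2$ otherwise, and let
$X=(X_1,\dots,X_n)$.

Given $(x,z)$, the variables $\zeta_0,X_1,\dots,X_n$ are independent
and, by (\ref{eq_mean}), $2\zeta_0$ has mean $\beta(x)$ and each $X_j$
has mean $\nph(x)$. Therefore
\begin{equation}\label{eq_h}
\Ex[2\zeta_0h(X)\mid x,z]=\beta(x)f(x)\ \ \mbox{ and }\ \
\Ex[h(X)^2\mid x,z]\leq\frac1n.
\end{equation}

Let $\cl G$ be the $\sigma$-algebra generated by $z$, $\zeta_0$ and
$(\lambda_j,\chi_j,t_j,\zeta_j)_{j=1}^n$. Once the variables
$(\lambda_j,\chi_j,t_j)_{j=1}^n$ are fixed, $x$ still has density $w$,
and $(z,\zeta_0,\dots,\zeta_n)$ is the tuple of samples of $r+1+n$
fixed characters. Hence $\Var\Ex[S\mid\cl G]\leq K(r+1+n)$. The
variable $Y=\Ex[S_0\mid\cl G]=\Ex[S\mid\cl G]-\Ex[S\mid z]$ thus
satisfies
$$\Ex Y^2=\Var\Ex[S\mid\cl G]-I(w,S;\alpha)\leq L+Kn\leq(n+1)L.$$
Since $S_0$ is a function of $(x,z)$ and $\zeta_0h(X)$ is
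$\cl G$-measurable, (\ref{eq_h}) gives
$$\Ex[S_0\beta f\mid z]=2\,\Ex[S_0\zeta_0h(X)\mid z]
=2\,\Ex[Y\zeta_0h(X)\mid z].$$
By the conditional Cauchy--Schwarz inequality and (\ref{eq_h}),
$$\Ex\,\big|\Ex[S_0\beta f\mid z]\big|^2\leq\frac4n\,\Ex Y^2
\leq\frac{4(n+1)}{n}L\leq8L.$$
\end{proof}

\section{Adjoining a new character}\label{s_adjoin}

We now show that $\kappa$ is asymptotically not increased when $w$ is
multiplied by $1+\frac14f\re\gamma_n$, or when $\re\gamma_n$ is added
to $S$. We first treat the idealised situation in which the new
character is independent of $\Gamma$. The point is that if any of the
sampled characters involves the new one then, after a change of
variables, one of the samples becomes redundant. The resulting saving
pays for the information introduced by the new factor.

\begin{lemma}\label{l_model}
Let $w$ be a density on $G$, $S\in C_{\bb{R}}(G)$, $K=\kappa(w,S)$,
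and let $f$ be $S$-admissible. Let $H$ be a cover and
$y\in\widehat H$ be such that $y^k\notin\Gamma$ for every integer $k$
that is non-zero in $\bb{K}$. Then, for all $r\geq1$ and
$\alpha\in\widehat H^r$,
$$I\big(w(1+\tfrac14f\re y),S;\alpha\big)\leq Kr
\ \ \mbox{ and }\ \ I(w,S+\re y;\alpha)\leq Kr.$$
\end{lemma}
\begin{proof}
Since $y\notin\Gamma$, the function $w(1+\frac14f\re y)$ is a density.
In case (A) we may assume, after passing to a cover of $H$, that
$\widehat H$ is divisible. The rule $\gamma y^k\mapsto k$
($\gamma\in\Gamma$, $k\in\bb{Z}$) gives a well-defined homomorphism
into the additive group of $\bb{K}$. It extends to a homomorphism
$\rho:\widehat H\to\bb{K}$, by the divisibility of $\bb{Q}$ in case
(A) and by linear algebra in case (B). Thus
$\Gamma\subseteq\ker\rho$ and $\rho(y)=1$.

If all the $\alpha_i$ belong to $\ker\rho$ then $\int_HuR_z\re y=0$
for all $u\in L^1(G)$ and $z\in\bb{T}^r$. By (\ref{eq_I}), both
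quantities in the statement are then equal to $I(w,S;\alpha)$, which
is at most $Kr$.

We may therefore assume that $\rho(\alpha_r)\neq0$. There is a
homomorphism $\tau:\bb{K}\to\widehat H$ with
$\tau(\rho(\alpha_r))=\alpha_r$; in case (A) we use here the
divisibility of $\widehat H$. The additive map $\rho\circ\tau$ fixes a
non-zero element of $\bb{K}$, and so is the identity. Hence
$\widehat H=\ker\rho\times\tau(\bb{K})$. Accordingly, $H=H_0\times V$,
where $H_0$, the dual of $\ker\rho$, is a cover of $G$. We write the
points of $H$ as $(x,v)$. The functions $w$, $S$ and $f$ depend only
on $x$, and
$$y(x,v)=\beta(x)\chi(v),\qquad
\alpha_i(x,v)=\alpha_i'(x)\chi_i(v),\ \ i=1,\dots,r,$$
where $\beta,\alpha_i'\in\widehat{H_0}$ and
$\chi,\chi_i\in\widehat V$. Moreover, $\chi\neq1$ and $\alpha_r'=1$.

Let $\alpha'=(\alpha_1',\dots,\alpha_{r-1}')$ and
$z_i'=z_i\overline{\chi_i(v)}$ for $i<r$. In the variables
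$(x,v,z',z_r)$, the Haar measure is unchanged and
$$R_z(x,v)=\big(1+\re(\overline{z_r}\chi_r(v))\big)
\prod_{i<r}\big(1+\re(\overline{z_i'}\alpha_i'(x))\big).$$
The tuple $z$ is a function of $(z',v,z_r)$, and the first factor
does not depend on $x$. It follows that each of the two variances we
have to estimate can only increase if we condition on $(z',v)$ instead
of $z$, and that $z_r$ can then be integrated out.

From now on, $\Ex$ and $\Var$ refer to the probability measure under
which $x\in H_0$ has density $w$, $z'$ is the tuple of samples of
$\alpha'$, and $v$ is uniformly distributed and independent of
$(x,z')$. We have
$$\Ex[S+\re y\mid z',v]=\Ex[S\mid z']
+\re\big(\chi(v)\Ex[\beta\mid z']\big).$$
The two summands are uncorrelated, because $\chi\neq1$. Hence
$$I(w,S+\re y;\alpha)\leq I(w,S;\alpha')+1\leq K(r-1)+1\leq Kr.$$

For the other inequality, let $g=\frac14f\re y$, and let $\Ex'$ and
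$\Var'$ refer to the probability measure given by
$\Ex'[\,\cdot\,]=\Ex[(1+g)\,\cdot\,]$. The mean of $g$ over $v$ is
zero, so $(x,z')$ has the same distribution under both measures.
Letting $S_0=S-\Ex[S\mid z']$, we obtain
$$\Var'\Ex'[S\mid z',v]
=I(w,S;\alpha')+\Ex'\big(\Ex'[S_0\mid z',v]\big)^2.$$
Since $\Ex[S_0\mid z',v]=0$, we have
$$\Ex'[S_0\mid z',v]=\frac{\Ex[S_0g\mid z',v]}{\Ex[1+g\mid z',v]}
=\frac{\re\big(\chi(v)\Ex[S_0\beta f\mid z']\big)}{4\,\Ex[1+g\mid z',v]}.$$
Using the bound $1+g\geq\frac34$, and Lemma \ref{l_cov} for the tuple
$\alpha'$ of length $r-1$, we find that
$$\Ex'\big(\Ex'[S_0\mid z',v]\big)^2
\leq\frac1{12}\,\Ex\,\big|\Ex[S_0\beta f\mid z']\big|^2
\leq Kr-I(w,S;\alpha').$$
Thus $I(w(1+g),S;\alpha)\leq\Var'\Ex'[S\mid z',v]\leq Kr$.
\end{proof}

A compactness argument transfers these estimates to $G$ itself.

\begin{proposition}\label{p_adjoin}
Let $w$ be a density on $G$, $S\in C_{\bb{R}}(G)$, and let $f$ be
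$S$-admissible. Let $c_n>0$ be the constant for which
$c_nw(1+\frac14f\re\gamma_n)$ is a density. Then

(i) \ $\limsup_{n\to\infty}
\kappa\big(c_nw(1+\frac14f\re\gamma_n),S\big)\leq\kappa(w,S)$;

(ii) $\limsup_{n\to\infty}\kappa(w,S+\re\gamma_n)\leq\kappa(w,S)$.
\end{proposition}
\begin{proof}
By (\ref{eq_equi}), $c_n\to1$. Let $K=\kappa(w,S)$ and
$M=\|S\|_\infty+1$, and write $(w_n,S_n)$ for the pair appearing in
(i) or in (ii). Suppose that the claim is false. After passing to a
subsequence, we have $\eps>0$, covers $H_n$ and tuples
$\alpha^{(n)}\in\widehat{H_n}^{r_n}$ with
$$I(w_n,S_n;\alpha^{(n)})>(K+\eps)r_n.$$
Then $1\leq r_n\leq M^2$, and so we may assume that $r_n=r$ for all
$n$.

Let $D=\Gamma\times\bb{Z}\times\bb{Z}^r$, and define homomorphisms
$\Phi_n:D\to\widehat{H_n}$ by
$$\Phi_n(\gamma,k,l)
=\gamma\,\gamma_n^k\prod_{i=1}^r\big(\alpha_i^{(n)}\big)^{l_i}.$$
As $D$ is countable, a diagonal argument allows us to assume that, for
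each $d\in D$, either $\Phi_n(d)=1$ for all large $n$, or
$\Phi_n(d)\neq1$ for all large $n$. The elements of the first kind
form a subgroup $D_0$ that meets $\Gamma$ trivially, and $D/D_0$ has
exponent $p$ in case (B). The dual $H$ of $D/D_0$ is therefore a cover
of $G$. Let $\Phi:D\to\widehat H$ be the quotient map, and
$y,\alpha_1,\dots,\alpha_r$ be the images of the standard generators
of $\bb{Z}\times\bb{Z}^r$. By the choice of $(\gamma_n)$, the
character $y$ satisfies the assumption of Lemma \ref{l_model}. Write
$(w_\infty,S_\infty)$ for $(w(1+\frac14f\re y),S)$ in case (i), and
for $(w,S+\re y)$ in case (ii).

For all $d\in D$ and $u\in L^1(G)$, we have
$$\int_{H_n}u\,\Phi_n(d)\longrightarrow\int_Hu\,\Phi(d).$$
Indeed, this holds for $u\in\Gamma$ by the definition of $D_0$, and
extends to $L^1(G)$ by linearity and density. Let $R_z^{(n)}$ and
$R_z$ be the products associated with $\alpha^{(n)}$ and
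$\alpha=(\alpha_1,\dots,\alpha_r)$. Expanding them, we see that
$$\int_{H_n}w_nR^{(n)}_z\to\int_Hw_\infty R_z\ \ \mbox{ and }\ \
\int_{H_n}S_nw_nR^{(n)}_z\to\int_HS_\infty w_\infty R_z$$
for every $z\in\bb{T}^r$; similarly,
$\int S_nw_n\to\int S_\infty w_\infty$. The function
$(a,b)\mapsto a^2/b$ is continuous on the cone $\{|a|\leq Mb\}$, and
the integrands in (\ref{eq_I}) are bounded by $2^rM^2$. By the
Dominated Convergence Theorem,
$$I(w_\infty,S_\infty;\alpha)
=\lim_{n\to\infty}I(w_n,S_n;\alpha^{(n)})\geq(K+\eps)r,$$
contradicting Lemma \ref{l_model}.
\end{proof}

\section{Construction of the set}\label{s_set}

The construction alternates two steps. The first supplies a function
$S$ for which $\delta$ is large and $\kappa$ is bounded.

\begin{lemma}\label{l_grow}
There is an increasing sequence $(b_j)_{j\in\bb{N}}$ of positive
integers such that, for every $j$ and every density $w$ on $G$, there
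exists $S\in C_{\bb{R}}(G)$ with $\|S\|_\infty\leq b_j$,
$\kappa(w,S)<2$ and $\delta(w,S)>j$.
\end{lemma}
\begin{proof}
By the Central Limit Theorem, the integrals
$\int_{\bb{U}^b}|\re(u_1+\dots+u_b)|\,du$ tend to infinity with $b$.
Choose $b=b_j$, increasing with $j$, so that the integral exceeds
$j+1$. For $T\in C_{\bb{R}}(G)$ and $0\leq i\leq b$, let
$$J_i(T)=\int_G\int_{\bb{U}^{b-i}}
\big|T(x)+\re(u_1+\dots+u_{b-i})\big|\,w(x)\,du\,dx.$$
We construct $T_0=0,T_1,\dots,T_b$ so that
$$\|T_i\|_\infty\leq i,\quad\kappa(w,T_i)<2,\quad J_i(T_i)>j+1,
\quad\Big|\int_GT_iw\Big|<1.$$
These conditions hold for $i=0$. By (\ref{eq_equi}), we have that
$J_{i+1}(T_i+\re\gamma_n)\to J_i(T_i)$ and
$\int_Gw\re\gamma_n\to0$. In view of Proposition \ref{p_adjoin} (ii),
we can take $T_{i+1}=T_i+\re\gamma_n$ for a large enough $n$. The
function $S=T_b$ satisfies $\delta(w,S)\geq J_b(S)-|\int_GSw|>j$.
\end{proof}

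The second step approximates an admissible function by an element of
$A(G)$ of bounded norm, at an arbitrarily small cost in $\kappa$ and
$\delta$.

\begin{lemma}\label{l_approx}
Let $w$ be a density on $G$, $\cl S\subseteq C_{\bb{R}}(G)$ be a
non-empty finite set and $\eps>0$. Suppose that $f$ is $S$-admissible
for every $S\in\cl S$. Then there exist a density $w'$ with
$\supp w'\subseteq\supp w$, and a real function $g\in A(G)$ with
$\|g\|_{A(G)}\leq8$, such that $|f-g|\leq\eps$ on $\supp w'$ and
$$\kappa(w',S)<\kappa(w,S)+\eps,\quad\delta(w',S)>\delta(w,S)-\eps,
\ \ \ S\in\cl S.$$
\end{lemma}
\begin{proof}
Let $m=f/4$ and $\theta=\int_{\bb{U}}(\re u)^2du$; thus
$\theta\in\{\frac12,1\}$. With respect to the probability measure
$(1+m(x)\re u)\,du$ on $\bb{U}$, the function $\re u$ has mean
$\theta m(x)$ and variance at most $1$. By (\ref{eq_equi}), for every
density $v$ and every $q\in C_{\bb{R}}(G)$,
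\begin{equation}\label{eq_var}
\lim_{n\to\infty}\int_G(q+\re\gamma_n-\theta m)^2(1+m\re\gamma_n)\,v
\leq\int_Gq^2v+1.
\end{equation}

Fix $M\in\bb{N}$, and let $w_0=w$ and $q_0=0$. We choose characters
$\chi_1,\dots,\chi_M$ successively, letting $w_i$ be the density
proportional to $w_{i-1}(1+m\re\chi_i)$ and
$q_i=q_{i-1}+\re\chi_i-\theta m$, in such a way that, for all
$S\in\cl S$,
$$\kappa(w_i,S)<\kappa(w,S)+\frac\eps2,\quad
\delta(w_i,S)>\delta(w,S)-\frac\eps2,\quad\int_Gq_i^2w_i\leq2i.$$
It suffices to take $\chi_i=\gamma_n$ with $n$ large enough. The first
condition is then preserved by Proposition \ref{p_adjoin} (i), the
second by (\ref{eq_equi}) and Lemma \ref{l_basic} (iii), and the third
by (\ref{eq_var}).

Let $g=\frac{4}{\theta M}\sum_{i=1}^M\re\chi_i$. Then
$\|g\|_{A(G)}\leq8$ and $g-f=\frac4{\theta M}q_M$, whence
$\int_G(g-f)^2w_M\leq128/M$. By Chebyshev's inequality, the integral
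of $w_M$ over the complement of the closed set $Z=\{|f-g|\leq\eps\}$
is at most $128/(M\eps^2)$. For large $M$ we may thus let $w'$ be the
density proportional to the restriction of $w_M$ to $Z$, and then
$\|w'-w_M\|_1\leq256/(M\eps^2)$. By Lemma \ref{l_basic} (ii) and
(iii), $w'$ has the required properties if $M$ is large enough.
\end{proof}

We can now construct the set.

\begin{theorem}\label{th_set}
Every non-empty open subset of $G$ contains a compact set $E$ which is
not a Helson set, and for which
\begin{equation}\label{eq_key}
\|P_h\circ\nph\|_{A(E)}\leq12\,\|h\|_*
\end{equation}
whenever $\nph\in\cl B_G$, $n\geq1$ and $h:\{-2,2\}^n\to\bb{R}$.
\end{theorem}
\begin{proof}
For each $n$, choose a countable dense subset of the separable space
$$\{h:\{-2,2\}^n\to\bb{R}\ :\ \|h\|_*\leq1\}\times\cl B_G,$$
and list all the corresponding functions $P_h\circ\nph$ in a single
sequence $(f_i)_{i\in\bb{N}}$. For fixed $n$, the map
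$(h,\nph)\mapsto P_h\circ\nph$ is continuous into $A(G)$. Hence
(\ref{eq_key}) will follow if $\|f_i\|_{A(E)}\leq12$ for every $i$.

Let $\eps_j=2^{-j}/b_j$, where $b_j$ is as in Lemma \ref{l_grow}, and
let $w_0$ be a density whose support lies in the given open set. We
construct, for $j\geq1$, a density $w_j$ with
$\supp w_j\subseteq\supp w_{j-1}$, a function $S_j\in C_{\bb{R}}(G)$
with $\|S_j\|_\infty\leq b_j$, and real functions
$g_{1,j},\dots,g_{j,j}\in A(G)$, such that
\begin{equation}\label{eq_ind1}
\kappa(w_j,S_k)<2\ \mbox{ and }\ \delta(w_j,S_k)>k,\ \ \ 1\leq k\leq j,
\end{equation}
and
\begin{equation}\label{eq_ind2}
|f_i-g_{i,j}|\leq\eps_{j+1}\ \mbox{ on }\supp w_j,\ \ \ 1\leq i\leq j.
\end{equation}

Suppose that this has been done up to $j-1$. Choose $S_j$ by applying
Lemma \ref{l_grow} to $w_{j-1}$. Let $e_j=f_j$ and, for $i<j$, let
$e_i$ be the function $2^j(f_i-g_{i,j-1})$ truncated at the levels
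$\pm1/b_j$. By (\ref{eq_ind2}), the truncation has no effect on
$\supp w_{j-1}$. Each of the functions $e_1,\dots,e_j$ is
$S_k$-admissible for all $k\leq j$. Apply Lemma \ref{l_approx} to them
one after another, starting with the density $w_{j-1}$, with
$\cl S=\{S_1,\dots,S_j\}$ and with $\eps$ sufficiently small. We
obtain a density $w_j$ satisfying (\ref{eq_ind1}), and real functions
$u_1,\dots,u_j\in A(G)$ of norm at most $8$, such that
$|e_i-u_i|\leq\eps_{j+1}$ on $\supp w_j$. Condition (\ref{eq_ind2})
then holds for
$$g_{j,j}=u_j,\qquad g_{i,j}=g_{i,j-1}+2^{-j}u_i,\ \ i<j.$$

Let $E=\cap_{j=0}^{\infty}\supp w_j$. For each $i$, the sequence
$(g_{i,j})_{j\geq i}$ converges in $A(G)$ to a function of norm at
most $8(1+\sum_{j>i}2^{-j})\leq12$. By (\ref{eq_ind2}), this function
agrees with $f_i$ on $E$, and (\ref{eq_key}) is proved.

Let $\mu$ be the weak* limit of a subsequence of the measures
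$w_j(x)dx$. It is a probability measure supported by $E$. Set
$\sigma_k=(S_k-\int S_k\,d\mu)\mu$. Passing to the limit in
(\ref{eq_ind1}), and using Lemma \ref{l_basic} (i), we obtain
$$\|\sigma_k\|\geq k\ \ \mbox{ and }\ \
\sup_{\gamma\in\Gamma}|\hat\sigma_k(\gamma)|\leq2\sqrt2,
\ \ \ k\in\bb{N}.$$
Thus the measures $\sigma_k$ are uniformly bounded as functionals on
$A(E)$, but not as functionals on $C(E)$. By the Open Mapping Theorem,
$A(E)\neq C(E)$.
\end{proof}

\section{Functions operating on $A(E)$}\label{s_calc}

In this section we convert (\ref{eq_key}) into a functional calculus,
pass to arbitrary non-discrete groups, and show that the resulting
growth rate is optimal.

For a bounded continuous function $F:\bb{R}\to\bb{C}$, let
$$\omega_F(t)=\sup\{|F(s+a)-2F(s)+F(s-a)| : s\in\bb{R},\ |a|\leq t\}$$
be its second modulus of smoothness. It is non-decreasing and
satisfies the standard inequality
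$\omega_F(\lambda t)\leq(1+\lambda)^2\omega_F(t)$ for
$\lambda,t\geq0$. The Besov class $B^1_{\infty,1}$ consists of the
functions $F$ for which
$$\|F\|_{B^1_{\infty,1}}
=\|F\|_\infty+\int_0^\infty\frac{\omega_F(t)}{t^2}\,dt<\infty.$$
It contains $e^{is}$, as well as every compactly supported function
with a H\"older continuous derivative. A change of variables shows
that
\begin{equation}\label{eq_scale}
\|F(t\,\cdot)\|_{B^1_{\infty,1}}\leq t\,\|F\|_{B^1_{\infty,1}},
\ \ \ t\geq1.
\end{equation}

The telescoping of Bernstein polynomials in the next lemma is a known
device in simulation; compare \cite{np} and the antithetic differences
in \cite{giles}.

\begin{lemma}\label{l_bern}
There is an absolute constant $C_0$ with the following property. For
every real $F\in B^1_{\infty,1}$ there exist functions
$h_k:\{-2,2\}^{2^k}\to\bb{R}$, $k\geq0$, such that
$$F=\sum_{k=0}^\infty P_{h_k}\ \mbox{ on }[-1,1]\ \ \mbox{ and }\ \
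\sum_{k=0}^\infty\|h_k\|_*\leq C_0\|F\|_{B^1_{\infty,1}}.$$
\end{lemma}
\begin{proof}
Let $h_0=F(X_1)$; then $\|h_0\|_*\leq\|F\|_\infty$. For $k\geq1$ and
$n=2^k$, let $M$ and $M'$ be the averages of the first $n/2$ and of
the last $n/2$ of the coordinates $X_1,\dots,X_n$, and set
$$h_k=F\Big(\frac{M+M'}2\Big)-\frac{F(M)+F(M')}2.$$
Then $\sum_{l=0}^kP_{h_l}(s)=\Ex_sF((X_1+\dots+X_n)/n)$, which tends
to $F(s)$ by the Law of Large Numbers.

The variable $Z=\sqrt n(M-M')/2$ has the form
$n^{-1/2}\sum_{i=1}^n\pm(X_i-s)$, where the summands are independent,
have mean zero and are bounded by $3$. Hence $\Ex_sZ^4\leq3^5$. Since
$$|h_k|\leq\omega_F(|Z|n^{-1/2})\leq(1+|Z|)^2\omega_F(n^{-1/2}),$$
we have $\|h_k\|_*\leq C_12^{k/2}\omega_F(2^{-k/2})$ for an absolute
constant $C_1$. Finally, by the monotonicity of $\omega_F$,
$$(1-2^{-1/2})\,2^{k/2}\omega_F(2^{-k/2})
\leq\int_{2^{-k/2}}^{2^{-(k-1)/2}}\frac{\omega_F(t)}{t^2}\,dt,$$
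and it remains to sum over $k$.
\end{proof}

We come to the main result of the paper.

\begin{theorem}\label{th_main}
Let $G$ be a non-discrete locally compact abelian group. There exist a
compact set $E\subseteq G$ and a constant $C>0$ such that

(i) \ $A(E)\neq C(E)$;

(ii) if $F\in B^1_{\infty,1}$ and $\nph\in A(E)$ is real, then
$F\circ\nph\in A(E)$ and
$$\|F\circ\nph\|_{A(E)}\leq
C\,\|F\|_{B^1_{\infty,1}}\,(1+\|\nph\|_{A(E)}).$$

\noindent In particular, every function with a locally H\"older
continuous derivative operates on $A(E)$, and $E$ is neither a Helson
set nor a set of analyticity.
\end{theorem}
\begin{proof}
Suppose first that $G$ is as in Section \ref{s_samples}, and let $E$
be given by Theorem \ref{th_set}. Then (i) holds. In (ii) we may
assume that $F$ is real. Let $t=1+\|\nph\|_{A(E)}$. Taking the real
part of a suitable extension, we find $\psi\in\cl B_G$ with
$\psi|_E=\nph/t$. Apply Lemma \ref{l_bern} to $F(t\,\cdot)$. Then
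$F\circ\nph=\sum_kP_{h_k}\circ\psi$ pointwise on $E$ and, by
(\ref{eq_key}) and (\ref{eq_scale}),
$$\sum_{k=0}^\infty\|P_{h_k}\circ\psi\|_{A(E)}
\leq12\,C_0\,t\,\|F\|_{B^1_{\infty,1}}.$$
As $A(E)$ is complete, (ii) follows.

Now let $G$ be arbitrary. If $G_0$ is a closed subgroup then the
restriction map from $A(G)$ to $A(G_0)$ is surjective
\cite[Section 2.7]{rudin}, so it is enough to find $E$ in some closed
subgroup. By the Principal Structure Theorem \cite[Section 2.4]{rudin},
$G$ contains either an infinite compact subgroup or a closed copy of
$\bb{R}$.

In the first case, let $\Delta$ be the dual of that compact subgroup.
Embed a countably infinite subgroup of $\Delta$ in a countable
divisible group, and extend the embedding to a homomorphism on
$\Delta$. The image $\Gamma$ is a countably infinite quotient of
$\Delta$. If $\Gamma$ is of bounded exponent then it is a direct sum
of cyclic groups of bounded order, and so has an infinite quotient of
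prime exponent. Thus $\Delta$ has a countably infinite quotient
satisfying (A) or (B). The dual of this quotient is a closed subgroup
of $G$ to which the first paragraph applies.

In the second case, apply the first paragraph to $\bb{T}$, with $E$
inside a short arc, and lift $E$ to an interval of $\bb{R}$. Since
$A(\bb{T})$ and $A(\bb{R})$ coincide locally
\cite[Section 2.7]{rudin}, the lifted set has the same restriction
algebra, with an equivalent norm.

Finally, a function with a locally H\"older continuous derivative on
an open interval agrees, on each compact subset of that interval, with
a function from $B^1_{\infty,1}$. It therefore operates on $A(E)$.
\end{proof}

For a compact set $E$ and $t\geq0$, let
$$\nu_E(t)=\sup\{\|e^{i\nph}\|_{A(E)} : \nph\in A(E)\mbox{ is real and }
\|\nph\|_{A(E)}\leq t\}.$$
It is classical that $\nu_{\bb{T}}(t)=e^t$ (see \cite{kahane}),
whereas $\nu_E(t)=O(t)$ as $t\to\infty$ for the set in Theorem
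\ref{th_main}. The following observation, in the spirit of \cite{k59},
shows that the latter bound is the best possible.

\begin{proposition}\label{p_sharp}
Let $E$ be a compact subset of a locally compact abelian group. If
$\nu_E(t)=o(t)$ as $t\to\infty$, then $E$ is a Helson set.
\end{proposition}
\begin{proof}
Let $\sum_{k\in\bb{Z}}c_ke^{iks}$ be a smooth $2\pi$-periodic function
equal to $s$ on $[-1,1]$; then $\sum_k(1+|k|)|c_k|<\infty$. Suppose
that $\nph\in A(E)$ is real, $\|\nph\|_\infty\leq1$ and
$t=\|\nph\|_{A(E)}\geq1$. Since $\nph=\sum_kc_ke^{ik\nph}$, we have
$$1\leq\sum_{k\in\bb{Z}}|c_k|\,\frac{\nu_E(|k|t)}{t}.$$
The function $\nu_E(t)/(1+t)$ is bounded, so the right hand side tends
to zero as $t\to\infty$, by dominated convergence. Hence $t$ is
bounded independently of $\nph$, and the norm of $A(E)$ is equivalent
to the uniform norm. As $A(E)$ is dense in $C(E)$, the two algebras
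coincide.
\end{proof}

\subsection{Schur multipliers of Toeplitz type}

Let $G$ be an infinite compact metrisable abelian group. A bounded
measurable function $\Psi$ on $G\times G$ is a Schur multiplier if
multiplying the integral kernels of the Hilbert--Schmidt operators on
$L^2(G)$ by $\Psi$ is bounded in the operator norm. For a closed set
$E\subseteq G$ and $\psi\in C(E)$, let
$E^*=\{(s,t):st^{-1}\in E\}$, and define $N\psi$ on $E^*$ by
$N\psi(s,t)=\psi(st^{-1})$. If $u\in C(G)$ then $Nu$ is a Schur
multiplier if and only if $u\in A(G)$, and in this case its multiplier
norm is $\|u\|_{A(G)}$ \cite{bf}. The next corollary should be
contrasted with Bourgain's theorem, quoted in the introduction.

\begin{corollary}\label{c_schur}
There exist a closed set $E\subseteq G$ and a constant $C>0$ such that

(i) \ for some $\psi\in C(E)$, the function $N\psi$ does not extend
from $E^*$ to a continuous Schur multiplier on $G\times G$;

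(ii) if $\psi\in C(E)$ is real and $N\psi$ extends to a continuous
Schur multiplier of norm $a$ then, for every $F\in B^1_{\infty,1}$,
the function $F\circ N\psi$ extends to a continuous Schur multiplier
of Toeplitz type of norm at most $C(1+a)\|F\|_{B^1_{\infty,1}}$.
\end{corollary}
\begin{proof}
Let $\Psi$ be a continuous Schur multiplier of norm $a$ extending
$N\psi$, and set $u(s)=\int_G\Psi(sr,r)\,dr$. Then $u$ is continuous,
$u|_E=\psi$, and $Nu(s,t)=\int_G\Psi(sr,tr)\,dr$ is an average of
Schur multipliers of norm $a$. Hence $\psi\in A(E)$ and
$\|\psi\|_{A(E)}\leq a$. Both claims now follow from Theorem
\ref{th_main}.
\end{proof}

The construction in Section \ref{s_set} relies on the Riemann--Lebesgue
Lemma, and so cannot be carried out in a discrete group. It leaves the
following questions unanswered.

\begin{question}
(i) \ Is every subset of $\bb{Z}$ either a Sidon set or a set of
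analyticity?

(ii) Is there a compact set $E\subseteq\bb{T}$, which is not a Helson
set, such that every continuously differentiable function operates on
$A(E)$?
\end{question}

\end{document}
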